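\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Pui}[1]{((#1^{1/\infty}))}
\DeclareMathOperator{\dcl}{dcl}
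\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Subanalytic equivalence relations\\ and leaves of $p$-adic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $\Qp$ with all restricted analytic functions eliminates imaginaries
once sorts are added for finite sets of leaves of singular analytic foliations of
$\Zp^m$. The same holds for every finite extension of $\Qp$. We also exhibit a
polynomial foliation of $\Zp^4$ whose leaves cannot be coded by cosets of definable
subgroups of $\GL_n$, nor by orbits of a definable action of a compact analytic group.
This answers a question of Haskell, Hrushovski and Macpherson in the negative.
\end{abstract}

\section{Introduction}

The subject of this paper is quotients of $p$-adic subanalytic sets. Let $E$ and $E'$
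be definable equivalence relations on sets $X$ and $X'$. One says that $E$
\emph{reduces} to $E'$ if some definable map $\sigma\colon X\to X'$ satisfies
$aEb\Leftrightarrow\sigma(a)E'\sigma(b)$. To eliminate imaginaries is to find an
explicit list of equivalence relations to which all others reduce.

For the field $\Qp$ this was done by Hrushovski, Martin and Rideau
\cite[Theorem~1.1]{HMR}, building on \cite{HHM1}: it is enough to add the
\emph{geometric sorts} $\GL_n(\Qp)/\GL_n(\Zp)$. Imaginaries have since been classified
in large classes of henselian fields \cite{HR,RV}, in languages without analytic
functions. For the subanalytic structure $\Qp^{\an}$ of Denef and van den Dries
\cite{DvdD}, Haskell, Hrushovski and Macpherson \cite{HHM2} showed that the geometric
sorts are insufficient. They suggested that some further explicit sorts might be
enough, and asked whether every imaginary can be coded in a quotient $\GL_n/H$ with $H$
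definable \cite[Question~1.5]{HHM2}. To our knowledge both problems have remained
open. The rationality theorems for subanalytic equivalence relations of Cluckers
\cite[Appendix]{HMR} and Nguyen \cite{Ngu} were proved by going around them.

Our first theorem supplies the sorts. Let $\xi_1,\dots,\xi_d$ be analytic vector fields
on $\Zp^m$ whose brackets are combinations of the $\xi_i$ with analytic coefficients.
Their flows, run for a small time, partition $\Zp^m$ into compact sets, which we call
\emph{leaves}.

\begin{theorem}\label{thm:A}
The theory of $\Qp^{\an}$ eliminates imaginaries after adding sorts for finite sets of
leaves.
\end{theorem}

\noindent The precise statement, for any finite extension of $\Qp$, is
Theorem~\ref{thm:EI}. It implies that every subanalytic equivalence relation reduces to
a closed one on some $\Zp^m$. The vector fields are given by power series converging on
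the whole polydisc, so no division enters the description of the sorts. Up to finite
covers, lattices are leaves of linear vector fields on a space of matrices.

The geometric sorts are both coset spaces of $\GL_n$ and orbit spaces of compact
groups. One would like to keep one of these features in the analytic case. Our second
theorem shows that neither can be kept.

\begin{theorem}\label{thm:B}
There is a polynomial foliation of $\Zp^4$ whose leaves cannot be coded in $\GL_n/H$
for any $n$ and any definable subgroup $H$. Nor can they be coded by the orbits of a
definable action of a compact analytic group.
\end{theorem}

\noindent See Theorem~\ref{thm:no} for the foliation, and for a version in which $H$
varies in a family. We do not treat general actions of non-compact groups, uniformity
in $p$, or the real closed and algebraically closed settings of \cite{HHM2}.

The proof in \cite{HMR} transfers imaginaries from algebraically closed valued fields.
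We argue directly instead. Given an imaginary $e$, we first find an analytically
parametrized box inside the class $e$ which is algebraic over $e$. This step starts
from Cluckers' idea of selecting discs of largest radius \cite[Appendix]{HMR}. The box
carries vector fields definable over $\acl^{\eq}(e)$, but they involve divisions and
roots. The main step, Proposition~\ref{prop:reg}, adds finitely many coordinates in
which they become power series. It is analogous to Weil's regularization of birational
group actions \cite{Weil}.

Theorem~\ref{thm:B} rests on the series $\sum_{n\geq1}x^n/(n+s)$, whose poles in $s$
accumulate $p$-adically at $0$. Small denominators of this kind are a classical source
of divergence \cite{Clark}. We also use the fact, familiar from the Galois theory of
equations with parameters \cite{CS}, that the equation of $x^s$ is not isomonodromic.

Section~\ref{sec:EI} defines the sorts and states the results.
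Sections~\ref{sec:box} and~\ref{sec:an} prove Theorem~\ref{thm:A}.
Section~\ref{sec:diff} is pure differential algebra, and is applied in
Section~\ref{sec:no} to prove Theorem~\ref{thm:B}.

\section{Elimination of imaginaries}\label{sec:EI}

\subsection{Subanalytic sets}

Fix a finite extension $L$ of $\Qp$, with valuation ring $R$ and uniformizer $\pi$. We
write $R\langle x\rangle$ and $L\langle x\rangle$ for the rings of restricted power
series, and $L\{x\}$ for the ring of series converging near $0$. These rings are
noetherian. The structure $L^{\an}$ has the field operations (with $0^{-1}=0$),
predicates for $n$th powers, and a function for each restricted series, extended by $0$
outside the unit polydisc. Every element of $L$ is named. \emph{Analytic} means locally
given by convergent series over $L$. An analytic function on a compact open set is
definable.

Let $M$ be a sufficiently saturated and homogeneous elementary extension of $L^{\an}$,
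with valuation ring $\OO$. Elements of $\OO[1/p]$ are \emph{bounded}, and elements of
$\bigcap_j\pi^j\OO$ are \emph{infinitesimal}. A bounded element $u$ is infinitesimally
close to a unique $\st(u)\in L$. We use the following known results.

\begin{fact}\label{fact}
\begin{enumerate}
\item $L^{\an}$ eliminates quantifiers and has definable Skolem functions. A definable
set is a finite union of definable analytic submanifolds, on each of which a given
definable function is analytic \cite{DvdD}. For finite extensions see
\cite[(3.31)]{DvdD}.
\item Cell decomposition holds \cite{Clu}. In particular, for a definable family of
subsets of $L$ there is $j$ with the following property. For each member there are at
most $j$ centres such that whether $y$ belongs to it depends only on the classes modulo
$1+\pi^jR$ of the differences between $y$ and the centres.
\item A substructure $F$ of $M$ is a henselian field, and $\dcl(F)$ is its relative
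algebraic closure in $M$; see \cite{DHM} and \cite[\S4.5, \S6.3]{CL}. This closure is
generated over $F$ by radicals \cite[Theorem~3.8]{PR}.
\end{enumerate}
\end{fact}

By (3) and compactness, a definable function is piecewise given by \emph{terms} built
from the field operations, restricted analytic functions and definable $n$th root
functions. By (1) and homogeneity, a definable subgroup of an analytic group is a
closed analytic subgroup. Its Lie algebra is definable, uniformly in families.

\subsection{Leaves}

\begin{definition}
A \emph{foliation} of $R^m$ is a tuple $\xi=(\xi_1,\dots,\xi_d)$ of vector fields with
coefficients in $R\langle x_1,\dots,x_m\rangle$ such that
$[\xi_i,\xi_j]\in\sum_kR\langle x\rangle\xi_k$ for all $i,j$. No condition on the rank
is imposed. For $t\in p^2R^d$ put
\[
\xi_t=\sum_it_i\xi_i,\qquad \Phi(x,t)=\sum_{n\geq0}\frac{\xi_t^n(x)}{n!}.
\]
Then $\Phi$ is a restricted series over $R$ in $x$ and $t/p^2$. The \emph{leaf} of
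$a\in R^m$ is $\Phi(a,p^4R^d)$.
\end{definition}

The next lemma is a $p$-adic form of Nagano's integrability theorem \cite{Nag}.

\begin{lemma}
The leaves partition $R^m$.
\end{lemma}

\begin{proof}
We have $\sum_n(-\ad\xi_t)^n\xi_j/(n+1)!=\sum_kN_{jk}(x,t)\xi_k$ for a matrix $N$ over
$R\langle x,t/p^2\rangle$ with $N\equiv1\bmod p$. The formula for the derivative of an
exponential gives
\[
\partial\Phi/\partial t_j=\sum_kN_{jk}(\Phi,t)\,\xi_k(\Phi).
\]
Fix $a$. The map $\Phi(a,\cdot)$ therefore carries
$\zeta_k=\sum_j(N^{-1})_{kj}(\Phi(a,t),t)\,\partial/\partial t_j$ to $\xi_k$. In the
coordinates $t/p^2$, the field $p^2\zeta_k$ is integral and congruent modulo $p$ to the
$k$th coordinate field. So for $u\in p^4R^d$ the series
$\Psi(t,u)=\sum_n\zeta_u^n(t)/n!$ converges, and $\Psi=t+u+p^5G(t/p^2,u/p^4)$ with $G$
restricted over $R$. Moreover $\Phi(\Phi(a,t),u)=\Phi(a,\Psi(t,u))$. For $t\in p^4R^d$,
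Hensel's lemma shows that $\Psi(t,\cdot)$ permutes $p^4R^d$. Thus every point in the
leaf of $a$ has the same leaf as $a$.
\end{proof}

Let $W$ be a group of permutations of the coordinates which permutes the $\xi_i$. Write
$a\,E_{\xi,W}\,b$ if $b$ lies in the leaf of $wa$ for some $w\in W$. We call
$R^m/E_{\xi,W}$ a \emph{foliation sort}. The set $R$ is a foliation sort, and so is any
product of foliation sorts. The group $W$ serves only to code finite sets: a set of $k$
leaves of $\xi$ is an element of the sort given by $k$ copies of $\xi$ on $R^{mk}$ and
the symmetric group permuting the copies.

\begin{theorem}\label{thm:EI}
For every $e\in M^{\eq}$ there is a leaf $\ell\subseteq\OO^m$ of some foliation such
that $\ell\in\acl^{\eq}(e)$ and $e\in\dcl^{\eq}(\ell)$. Consequently $L^{\an}$
eliminates imaginaries in the foliation sorts, and every definable equivalence relation
reduces to some $E_{\xi,W}$.
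\end{theorem}

For the second result, take coordinates $(s,x,z,r)$ on $R^4$ and the vector fields
\begin{equation}\label{eq:ex}
\xi_0=(1-x)(x\partial_x+sz\partial_z)-xz^2\partial_z,\qquad
r\partial_s,\qquad r\partial_x,\qquad r\partial_z .
\end{equation}
All brackets are combinations of the last three fields, so this is a foliation.

\begin{theorem}\label{thm:no}
Let $E$ be the relation of lying on the same leaf of \eqref{eq:ex}.
\begin{enumerate}
\item Let $(H_c)_{c\in L^l}$ be a definable family of subgroups of $\GL_n(L)$. Then $E$
does not reduce to the relation ``$c=c'$ and $gH_c=g'H_c$'' on $L^l\times\GL_n(L)$.
\item Let $G$ be a compact analytic group acting definably on a definable subset of
$L^n$. Then $E$ does not reduce to the orbit relation of $G$.
\end{enumerate}
\end{theorem}

\begin{remark}
In (2) we view $G$ as a compact open set with analytic group operations. The action
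need not be continuous. In (1) the groups need not be compact. A finite product of
sorts $\GL_n/H$ embeds in a single one, so (1) covers products. Parameters from $M$ in
the groups or the reductions make no difference, since $L\prec M$.
\end{remark}

\section{Analytic boxes in definable sets}\label{sec:box}

A \emph{ball} will always be a set $t_0+\pi^jR^d\subseteq L^d$ with $j\in\mathbb N$.
For $U\subseteq L^d$ compact and open, let $\cA(U)$ be the ring of functions
\[
h\colon U(M)\to M,\qquad h(t)=F(b,t),
\]
where $b\in\OO^k$ for some $k$ and $F$ is analytic on $R^k\times U$. The function
$h^0=F(\st b,\cdot)$ satisfies $\st h(t)=h^0(\st t)$, and $h$ is a unit exactly when
$h^0$ has no zero. These functions are closed under differentiation, composition, and
gluing along finite partitions into balls. The products $uh$ with $u\in M$ and
$h\in\cA(U)$ form a ring $M\cA(U)$. We call $uh$ a \emph{quasi-unit} if $u\neq0$ and
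$h$ is a unit of $\cA(U)$.

\begin{lemma}\label{lem:max}
Let $h\in M\cA(U)$.
\begin{enumerate}
\item There is a finite partition of $U$ into balls on each of which either $h=0$, or
$h=ug$ with $u\in M^*$, $g\in\cA$ and $g^0$ a nonzero power series converging on the
ball.
\item If all values of $h$ are bounded, then $h\in\cA(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), after partitioning and rescaling we may assume that $U=R^d$ and $h=F(b,\cdot)$
with $F=\sum_\alpha F_\alpha(y)t^\alpha\in L\langle y,t\rangle$. Ideals of
$L\langle y\rangle$ are finitely generated and closed. By the open mapping theorem,
$F=\sum_{i\leq l}F_{\alpha_i}G_i$ for some $\alpha_i$ and some
$G_i\in L\langle y,t\rangle$. Let $u=F_{\alpha_j}(b)$ have the largest absolute value
among the $F_{\alpha_i}(b)$. If $u=0$ then $h=0$. Otherwise
$g=\sum_i(F_{\alpha_i}(b)/u)G_i(b,\cdot)$ lies in $\cA(U)$, and the coefficient of
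$t^{\alpha_j}$ in $g^0$ is $1$.

For (2), evaluate at a point where $g^0\neq0$ to see that $u$ is bounded.
\end{proof}

\begin{lemma}\label{lem:gen}
Let $U$ be a ball, and let $X\subseteq U(M)$ and $h\colon U(M)\to M$ be $M$-definable.
There is a ball $U'\subseteq U$ such that $U'(M)$ is contained in $X$ or disjoint from
it, and $h$ is zero or a quasi-unit on $U'(M)$.
\end{lemma}

\begin{proof}
Call a function \emph{good} if every ball in $U$ contains a ball on which it lies in
$M\cA$. By Lemma~\ref{lem:max}, for any given $j$ the smaller ball can be chosen so
that the function is $0$ or $ug$, where $g\in\cA$ takes its values in $1+\pi^j\OO$. So
good functions are closed under the field operations. They are also closed under
restricted analytic functions. Indeed, on a suitable ball either all the arguments are
$\OO$-valued, and hence in $\cA$, or the result is $0$. For $j$ large, whether $ug$ is
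an $n$th power does not depend on the point. Quantifier elimination now gives the
assertion about $X$.

Suppose $h$ is definable and $h^n=ug$ as above. For $j$ large, $g=g_1^n$ with $g_1$ a
unit of $\cA$. Then $h/g_1$ takes finitely many values, so it is constant on a smaller
ball by the assertion about sets. Thus all terms are good, and so are all definable
functions.
\end{proof}

\begin{definition}
Let $I\subseteq\{1,\dots,n\}$ and let $U\subseteq L^I$ be a ball. A \emph{chart} is a
map $\varphi\colon U(M)\to\OO^n$ of the form
\[
\varphi_i(t)=g_i(t)+\rho_it_i\quad(i\in I),\qquad\varphi_i(t)=g_i(t)\quad(i\notin I),
\]
where $\rho_i\in\OO\setminus\{0\}$ and $g_i\in\cA(U)$ depends only on the $t_j$ with
$j<i$. Its image $P$ is a \emph{box}. A \emph{standard subset} of $P$ is a set
$\varphi(V(M))$ with $V\subseteq U$ compact and open.
\end{definition}

\begin{lemma}\label{lem:chart}
Let $\varphi$ be a chart of $P$. If $\psi\colon V(M)\to P$ has components in $\cA(V)$,
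then so does $\varphi^{-1}\circ\psi$. Each standard subset of $P$ is algebraic over the
code of $P$.
\end{lemma}

\begin{proof}
Write $\tau=\varphi^{-1}\circ\psi$. By induction on $i$, the function
$\tau_i=(\psi_i-g_i(\tau))/\rho_i$ lies in $M\cA(V)$. It is bounded, so it lies in
$\cA(V)$ by Lemma~\ref{lem:max}. For $U'$ compact and open, $\tau(t)\in U'(M)$ if and
only if $\tau^0(\st t)\in U'$. So the standard subsets do not depend on the chart.
There are countably many, and the automorphisms fixing $P$ permute them.
\end{proof}

\begin{proposition}\label{prop:box}
Let $A=\acl^{\eq}(A)$ be small. Every nonempty $A$-definable set $X\subseteq\OO^n$
contains an $A$-definable box.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $P'$ be an $A$-definable
box, with chart $\varphi$ on $U$, inside the projection of $X$ to $\OO^{n-1}$. For
$x\in P'$ let $\mathcal B(x)$ be the set of discs $y+\rho\OO$ of largest radius
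contained in the fibre $X_x$. If the fibre is finite these are its points, and
$\rho=0$. The size of $\mathcal B(x)$ is uniformly finite. Indeed, if $\rho\neq0$ then
the next larger disc meets both $X_x$ and its complement. By Fact~\ref{fact}(2), it
lies within a fixed multiple of $|\rho|$ of one of the centres.

Choose centres and radii for these discs by Skolem functions. By Lemma~\ref{lem:gen},
after shrinking $U$ we have
\[
\mathcal B(\varphi(t))=\{g_j(t)+\rho\OO: 1\leq j\leq l\}
\]
with $g_j\in\cA(U)$ and $\rho$ constant. The smaller $P'$ is still $A$-definable by
Lemma~\ref{lem:chart}. For $g\in\cA(U)$ put
$P_g=\{(\varphi(t),y): y\in g(t)+\rho\OO\}$. Then $P_{g_1}$ is a box in $X$. By
saturation, it suffices to show that it has at most $2^{\aleph_0}$ conjugates over $A$.

The sets $P'$, $\rho\OO$ and $\bigcup_jP_{g_j}$ are $A$-definable. By
Lemma~\ref{lem:chart}, a conjugate of $P_{g_1}$ therefore has the form $P_g$ with
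$g\in\cA(U)$, and it lies in $\bigcup_jP_{g_j}$. Partition $U$ as in
Lemma~\ref{lem:max}(1) for all the functions $g-g_j$ at once. On a ball of the
partition, either $g=g_j$ for some $j$, or $g-g_j=u_jh_j$ for all $j$, with each
$h_j^0$ a nonzero power series. In the second case choose a point at which no $h_j^0$
vanishes. There $|g-g_j|\leq|\rho|$ for some $j$, so $u_j$ is a bounded multiple of
$\rho$. In both cases $g=g_j+\rho h$ on the ball, for some $j$ and some $h\in\cA$. Over
this ball $P_g$ is determined by $j$ and $h^0$. There are at most $2^{\aleph_0}$
choices for the partition and these data.
\end{proof}

\section{The subanalytic case}\label{sec:an}

Fix $e\in M^{\eq}$ and put $A=\acl^{\eq}(e)$. Every element of $M$ is interdefinable
with an element of $\OO$, so $e$ is a value of a $\emptyset$-definable function
$\epsilon$ on some $\OO^n$. By Proposition~\ref{prop:box} there is an $A$-definable box
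$P\subseteq\epsilon^{-1}(e)$. Fix a chart $\varphi\colon U(M)\to P$, with coordinates
$t_1,\dots,t_d$, and use it to identify functions on $P$ with functions on $U(M)$. We
write $x$ for the tuple of coordinate functions of $\OO^n$, restricted to $P$. To
\emph{shrink} is to replace $U$ by a smaller ball. This keeps $P$ definable over $A$.

\subsection{Vector fields on a box}

The chart need not be $A$-definable. However, any point of $P$ can be used to choose
one.

\begin{lemma}\label{lem:choice}
Let $Z\subseteq M^k$ be nonempty and $A$-definable. After shrinking, some
$\emptyset$-definable function maps $P$ into $Z$.
\end{lemma}

\begin{proof}
For $a\in P$, the set $N=\dcl(a)$ is an elementary substructure and $e\in N^{\eq}$. So
$A\subseteq N^{\eq}$, and $Z$ has a point in $N$. By compactness, $P$ is covered by
finitely many preimages of $Z$ under $\emptyset$-definable functions. Now apply
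Lemma~\ref{lem:gen}.
\end{proof}

\begin{lemma}\label{lem:frame}
After shrinking, there is $(a_{ij})\in\GL_d(\cA(U))$ such that the derivations
$\partial_i=\sum_ja_{ij}\,\partial/\partial t_j$ send $A$-definable elements of
$\cA(U')$ to $A$-definable elements, for every ball $U'\subseteq U$.
\end{lemma}

\begin{proof}
Write $\varphi=F(b_0,\cdot)$, and let $Z$ be the set of $b$ such that $F(b,\cdot)$ is a
chart of $P$. It is $A$-definable. Let $x\mapsto b(x)\in Z$ be given by
Lemma~\ref{lem:choice}. Define $\partial_i$ at the point $x$ to be the $i$th coordinate
vector of the chart $F(b(x),\cdot)$. This prescription uses no parameters.

At each point, $(a_{ij})$ is the Jacobian matrix of a change of charts. By
Lemma~\ref{lem:chart}, it and its inverse are bounded there. By Lemma~\ref{lem:gen},
their entries lie in $\cA(U)$ after shrinking.
\end{proof}

Write $[\partial_i,\partial_j]=\sum_k\gamma_{ij}^k\partial_k$ with
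$\gamma_{ij}^k\in\cA(U)$. The vectors $\partial_kx$ are linearly independent at every
point, so the $\gamma_{ij}^k$ are $A$-definable. Let $w$ be the tuple consisting of $x$
and the $\gamma_{ij}^k$. Below, $D$ ranges over all words in
$\partial_1,\dots,\partial_d$, including the empty word.

\begin{lemma}\label{lem:c}
After shrinking, there are a compact open set $V$ and a $\emptyset$-definable function
$c$ with $c(P)\subseteq V(M)$, such that for every $D$ we have $Dw=G_D(c)$ with $G_D$
analytic on $V$.
\end{lemma}

\begin{proof}
Choose $b_0\in\OO^k$ and analytic functions on $V=R^k\times U$ with
$\varphi=F(b_0,\cdot)$, $w=G(b_0,\cdot)$ and $a_{ij}=F_{ij}(b_0,\cdot)$. Let $Z$ be the
set of $b\in\OO^k$ such that $F(b,\cdot)$ is a chart of $P$ in which $w$ is expressed
by $G(b,\cdot)$, and each $\partial_i$ by $\sum_jF_{ij}(b,\cdot)\,\partial/\partial
t_j$. This set is $A$-definable and contains $b_0$.

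Let $b(x)\in Z$ be given by Lemma~\ref{lem:choice}. Define $t(x)$ by $F(b(x),t(x))=x$,
and put $c(x)=(b(x),t(x))$. We obtain $G_D$ by applying to $G$ the word $D$ in the
operators $\sum_jF_{ij}\,\partial/\partial t_j$ on $V$.
\end{proof}

\subsection{Regularization}

Shrink again, so that $c$ is given on $P$ by terms in $x$ and each of their finitely
many subterms is zero or a quasi-unit. Fix $t_0\in U$. Let $\cH$ be the direct limit of
the rings $\cA(U')$ over the balls $U'\ni t_0$.

For a finite tuple $y$ in $\cH$, let $L\{y\}$ be the ring of all $G(y)$, where $G$ is a
power series over $L$ converging near $y^0(t_0)$. It is a quotient of a ring of
convergent series, so it is noetherian. We say that such rings are of \emph{finite
type}. For an arbitrary set $S\subseteq\cH$, let $L\{S\}$ be the union of the $L\{y\}$
over the finite tuples $y$ in $S$. Call $L\{S\}$ \emph{stable} if it is closed under
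the $\partial_i$. By the chain rule, this holds as soon as
$\partial_iS\subseteq L\{S\}$ for all $i$.

\begin{proposition}\label{prop:reg}
There is a finite tuple $y$ of $A$-definable germs such that $L\{y\}$ is stable and
contains $w$.
\end{proposition}

\begin{proof}
Call a ring $B=L\{S\}$ \emph{admissible} if it is stable, contains $w$, consists of
$A$-definable germs, and $L\{B,c\}$ is of finite type. By Lemma~\ref{lem:c}, the ring
$L\{Dw:D\}$ is admissible. It suffices to find an admissible ring containing $c$, since
such a ring is itself of finite type.

\begin{claim}\label{claim}
Let $B$ be admissible and let $f_1,f_2\in B$ be quasi-units. Let $g\in\cH$ be
$A$-definable with $g^q=f_1/f_2$ for some $q\geq1$. Then $B\cup\{g\}$ is contained in
an admissible ring.
\end{claim}

\begin{proof}
For $f\in\{f_1,f_2\}$, all the $Df/f$ lie in $\cH$, because $f$ is a constant times a
unit. Put $B'=L\{B,\,g,\,Df_1/f_1,\,Df_2/f_2:D\}$. This ring is stable, since
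\[
\partial_i\Big(\frac{Df}{f}\Big)=\frac{\partial_iDf}{f}
-\frac{Df}{f}\,\frac{\partial_if}{f},\qquad
\partial_ig=\frac gq\Big(\frac{\partial_if_1}{f_1}-\frac{\partial_if_2}{f_2}\Big).
\]
The $Df$ lie in the noetherian ring $B^+=L\{B,c\}$. So they are all $B^+$-linear
combinations of finitely many $D_jf$. Dividing by $f$, we see that $L\{B',c\}$ is
generated by $B^+$, $g$ and finitely many $D_jf_1/f_1$ and $D_jf_2/f_2$. Hence $B'$ is
admissible.
\end{proof}

For each nonzero subterm $f$ of $c$, one of $f$ and $1/f$ lies in $\cH$. We go through
the subterms in order of complexity and enlarge the admissible ring $B$, so that
$f\in B$ if $f\in\cH$, and $1/f\in B$ otherwise. Variables and constants are in $B$
from the start. Suppose $f\neq0$ is obtained from earlier subterms by a field operation
or a root. Then a power of $f$ is a quotient of two quasi-units of $B$, and
Claim~\ref{claim} applies to $f$ or to $1/f$. Suppose $f\neq0$ is a restricted analytic
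function of earlier subterms. Then near $t_0$ these are $\OO$-valued, so they lie in
$B$, and so does $f$. At the end $B$ contains $c$, because $c$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EI}]
Take $y=(y_1,\dots,y_m)$ as in Proposition~\ref{prop:reg}. Subtracting constants, we
may assume $y^0(t_0)=0$. Let $Y$ be a tuple of $m$ variables and let $J$ be the kernel
of $L\{Y\}\to L\{y\}$. By stability there are vector fields $\xi_1,\dots,\xi_d$ with
coefficients in $L\{Y\}$ such that
\[
(\xi_iG)(y)=\partial_i(G(y))\qquad(G\in L\{Y\}).
\]
They preserve $J$. Let $\mathcal J$ be the module of vector fields with coefficients in
$J$, and let $\xi_{d+1},\dots,\xi_{d'}$ generate it. As $\gamma_{ij}^k\in L\{y\}$, the
brackets of $\xi_1,\dots,\xi_d$ are combinations of $\xi_1,\dots,\xi_d$ modulo
$\mathcal J$. Also $[\xi_i,\mathcal J]\subseteq\mathcal J$ for all $i\leq d'$. So
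$\sum_{i\leq d'}L\{Y\}\xi_i$ is closed under brackets. Finally, $x=X(y)$ for a tuple
$X$ of convergent series.

Replace $y$ by $y/\pi^j$ with $j$ large, so that the finitely many series involved lie
in $L\langle Y\rangle$. Shrink $U$ around $t_0$ so that $y$ is $\OO$-valued and the
identities
\[
x=X(y),\qquad \xi_i(y)=\partial_iy\quad(i\leq d),\qquad \xi_i(y)=0\quad(i>d)
\]
hold on $U(M)$. For $l$ large, $(\pi^l\xi_1,\dots,\pi^l\xi_{d'})$ is a foliation of
$R^m$. Let $\ell\subseteq\OO^m$ be the leaf of $y(t_0)$.

Near $t_0$, the functions $y$ and $a_{ij}$ are convergent power series in $t$ and a
parameter $b$. So for $l$ large the flow
$\Psi(\tau)=\exp(\pi^l\sum_i\tau_i\partial_i)(t_0)$ is defined for $\tau\in p^4\OO^d$.
Comparing Lie series gives $\ell=y(\Psi(p^4\OO^d))$. For $l$ large, Hensel's lemma
gives
\[
\Psi(p^4\OO^d)=t_0+\pi^lp^4\,\OO^d\cdot\big(a_{ij}^0(t_0)\big).
\]
Both deductions are valid in $L$ for all parameters near $\st b$ which satisfy the
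identities above, so they transfer to $M$. Thus $\ell$ is the image of a standard
subset of $P$ under the $A$-definable map $y$, and so $\ell\in\acl^{\eq}(e)$. The
function $\epsilon\circ X$ has the constant value $e$ on $\ell$, so
$e\in\dcl^{\eq}(\ell)$.

It follows that $e$ is interdefinable with the finite set of conjugates of $\ell$ over
$e$, which is an element of a foliation sort. By compactness, any definable quotient is
a finite disjoint union of definable pieces, each embedding in a foliation sort $S_i$.
It then embeds in the foliation sort $R\times\prod_iS_i$, and a Skolem function lifts
this embedding to a reduction.
\end{proof}

\section{A divergent differential equation}\label{sec:diff}

\subsection{First integrals}

Let
\[
\mathbb F=\bigcup_mL\{s,\ x/s^m,\ z/x^m,\ r/z^m\}\big[1/(sxzr)\big]
\subseteq L((s))((x))((z))((r)).
\]
A nonzero convergent series is a finite sum of distinct monomials times units. When $m$
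is increased sufficiently, the leading monomial divides the others. So every nonzero
element of $\mathbb F$ is a Laurent monomial times a unit of one of the rings
$L\{s,x/s^m,z/x^m,r/z^m\}$. In particular $\mathbb F$ is a field. Let $\kappa$ be the
subfield of elements involving only $s$ and $x$.

Write $k\Pui{t}=\bigcup_Nk((t^{1/N}))$ for the field of Puiseux series over $k$. Let
$K_0$ be the algebraic closure of $\kappa$ in $\bar L\Pui{s}\Pui{x}$, and put
\[
K_1=K_0\Pui{z},\qquad K_2=K_1\Pui{r}\supseteq\mathbb F .
\]
These fields are algebraically closed. They carry the commuting derivations
$\delta_1=\partial_s$, $\delta_2=x\partial_x$ and $\delta_3=z\partial_z$. Put
$f=x/(1-x)$ and
\[
\xi=\frac{\xi_0}{1-x}=\delta_2+(s-fz)\delta_3,\qquad\eta=z\delta_3,
\qquad\text{so that}\qquad[\xi,\eta]=s\eta .
\]
We show that various objects which are invariant along $\xi$ must also be invariant
along $\eta$.

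\begin{lemma}\label{lem:div}
The equation $(\delta_2+s)u=f$ has no solution in $K_0$. For $q\in\mathbb Q^*$, the
equation $(\delta_2+qs)u=0$ has no nonzero solution in $K_0$.
\end{lemma}

\begin{proof}
For the second assertion, look at the lowest power of $x$ in $u$. For the first, taking
a trace would give a solution in $\kappa$. The only solution in $L((s))((x))$ is
$\sum_{n\geq1}x^n/(n+s)$. The coefficients of the powers of $x$ in an element of
$\kappa$ converge on a common punctured disc around $s=0$. But $1/(n+s)$ has radius of
convergence $|n|$, which can be arbitrarily small.
\end{proof}

\begin{lemma}\label{lem:form}
Let $\alpha_2,\alpha_3\in K_1$ satisfy $\delta_3\alpha_2=\delta_2\alpha_3$ and
$\alpha_2+(s-fz)\alpha_3\in K_0$. Then $\alpha_3=0$.
\end{lemma}

\begin{proof}
Write $\alpha_3=\lambda+\delta_3\psi$, where $\lambda\in K_0$ and $\psi$ has no term in
$z^0$. The first hypothesis gives $\delta_2\lambda=0$ and
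$\alpha_2\in\delta_2\psi+K_0$. The second then gives $\xi\psi-\lambda fz\in K_0$.
Suppose $\psi\neq0$, with lowest term $\psi_qz^q$. Then $(\delta_2+qs)\psi_q$ equals
$\lambda f$ if $q=1$, and $0$ otherwise. This contradicts Lemma~\ref{lem:div}. So
$\psi=0$, and hence $\lambda=0$.
\end{proof}

Let $C$ be the field of constants of $\xi$ in $K_1$. It is algebraically closed.
Lemma~\ref{lem:form}, applied to $\alpha_j=\delta_ju$ with $u\in C$, shows that
$\delta_2$, $\delta_3$ and $\eta$ vanish on $C$.

\begin{lemma}\label{lem:orbit}
Let $G$ be a linear algebraic group with a representation, both defined over $C$. Let
$v$ be a $K_1$-point of the representation with $\xi v\in\Lie(G)_{K_1}v$. Then the
Zariski closure of $Gv$ is defined over $C$, and $\eta v\in\Lie(G)_{K_1}v$.
\end{lemma}

\begin{proof}
Let $Q$ be a polynomial vanishing on $Gv$, and let $Q^\xi$ be obtained by applying
$\xi$ to its coefficients. For $g\in G(C)$ we have
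$0=\xi(Q(gv))=Q^\xi(gv)+dQ_{gv}(g\,\xi v)$. The last term vanishes because $g\,\xi v$
is tangent to the orbit. As $G(C)$ is Zariski dense, the ideal of $Gv$ is stable under
$\xi$. Taking reduced echelon bases in each degree, we see that it is generated by
polynomials $Q$ over $C$. For these, $dQ_v(\eta v)=\eta(Q(v))=0$. So $\eta v$ is
tangent to the orbit at $v$.
\end{proof}

\begin{proposition}\label{prop:coset}
Let $\fh\subseteq\gl_n(C)$ be a Lie subalgebra and let $\sigma\in\GL_n(K_1)$. If
$\sigma^{-1}\xi\sigma\in\fh_{K_1}$, then $\sigma^{-1}\eta\sigma\in\fh_{K_1}$.
\end{proposition}

\begin{proof}
Let $H$ be the smallest algebraic subgroup of $\GL_n$ over $C$ whose Lie algebra
contains $\fh$. It is connected, and $\Lie[H,H]=[\fh,\fh]$ by Chevalley's theorem
\cite[\S7]{Bor}. By Lemma~\ref{lem:orbit}, the coset $\sigma H$ is defined over $C$.
Translating by one of its $C$-points, we may assume $\sigma\in H(K_1)$.

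The group $H/[H,H]$ is a product of copies of $\mathbb G_m$ and $\mathbb G_a$. Let
$u_i$ and $v_j$ be the corresponding coordinates of $\sigma$. For a derivation $\delta$
over $C$, the condition $\sigma^{-1}\delta\sigma\in\fh_{K_1}$ is thus the vanishing of
finitely many expressions
\[
\alpha(\delta)=\sum_ic_i\,\delta u_i/u_i+\sum_jc_j'\,\delta v_j,\qquad c_i,c_j'\in C.
\]
As $\alpha(\xi)=0$, Lemma~\ref{lem:form} applies to $\alpha(\delta_2)$ and
$\alpha(\delta_3)$. It gives $\alpha(\eta)=0$.
\end{proof}

\subsection{Connections}

The rest of this section is needed only for Theorem~\ref{thm:no}(2). Over a field with
commuting derivations $\delta_j$, a \emph{connection} is a finite-dimensional vector
space with commuting operators $\nabla_j$ satisfying the Leibniz rule. A \emph{closed
form} is a tuple $\alpha$ of scalars with $\delta_i\alpha_j=\delta_j\alpha_i$. To
\emph{twist} by $\alpha$ is to replace $\nabla_j$ by $\nabla_j+\alpha_j$. For a linear
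combination $\delta$ of the $\delta_j$, we define $\nabla_\delta$ and $\alpha(\delta)$
by linearity. Over a field of Puiseux series, a \emph{lattice} is the span of a basis
over the valuation ring.

The following is a form of the Turrittin--Levelt theorem; compare \cite{LvdE} and
\cite[\S2]{Ked}. We recall the argument, since we also need it when $t\partial_t$ is
not among the derivations.

\begin{lemma}\label{lem:TL}
Let $k$ be algebraically closed of characteristic $0$. Let $\delta_1,\dots,\delta_n$ be
commuting nonzero derivations of $K=k\Pui{t}$, each acting coefficientwise or equal to
$t\partial_t$. Let $V$ be a connection over $K$.
\begin{enumerate}
\item $V$ is a direct sum of connections, each having a lattice stable under all
$\nabla_j-\alpha_j$, for some closed form $\alpha$ involving only negative powers of
$t$.
\item Suppose that $\delta_n=t\partial_t$, the other $\delta_j$ act coefficientwise,
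and $V$ is simple. Then $V$ is a twist of $V_0\otimes_kK$, where $V_0$ is a connection
over $k$ on which $\nabla_n=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take first a single operator $\nabla$, and use induction on $m=\dim V$. The polar
part of the trace of the matrix of $\nabla$ does not depend on the basis. Subtracting a
scalar, assume it is zero. Choose a cyclic vector $v$ and write
$\nabla^mv=\sum_{i\geq1}a_i\nabla^{m-i}v$. Then $a_1$ is integral. If all the $a_i$ are
integral, there is a stable lattice. Otherwise let $q=\max(-\ord(a_i)/i)>0$. In the
basis $t^{qi}\nabla^iv$, the matrix of $t^q\nabla$ is integral. Its reduction has trace
zero and is not nilpotent, so it has two distinct eigenvalues. Successive approximation
lifts the resulting splitting to $V$, and the induction applies.

Thus $V=\bigoplus_aV_a$, where $a$ runs over distinct polar parts and $\nabla-a$
preserves a lattice in $V_a$. For $a\neq b$, no nonzero linear map $V_a\to V_b$
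commutes with $\nabla$. The off-diagonal blocks of the other $\nabla_j$ are such maps,
so they vanish. We can therefore decompose for each $\nabla_j$ in turn. On a final
summand $V'$, the scalar $\alpha_j$ is the polar part of the trace of $\nabla_j$,
divided by $\dim V'$. So $\alpha$ is closed. The operators $\nabla_j-\alpha_j$ commute,
and each preserves some lattice. The iterated images of a basis are therefore bounded.
They are defined over a single $k((t^{1/N}))$, so they span a common stable lattice.

(2) After twisting, there is a stable lattice. The residue of $\nabla_n$ commutes with
the other operators, so its eigenvalues are constants. Choose an eigenvalue $\lambda$
such that $\lambda-q$ is not an eigenvalue for any rational $q>0$. An eigenvector then
lifts term by term to $V$. After a further twist, $V_0=\ker\nabla_n$ is nonzero. It is
stable under the other $\nabla_j$, and $V_0\otimes_kK\to V$ is injective, hence
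bijective.
\end{proof}

Given a derivation, we write $[a]$ for the differential module of rank one with
generator $v$ and $\nabla v=av$. Two such modules are isomorphic exactly when their
scalars differ by a logarithmic derivative.

\begin{lemma}\label{lem:factor}
If $V$ is a connection over $K_1$, then $[s]$ is not a composition factor of
$(V,\nabla_\xi)$.
\end{lemma}

\begin{proof}
Suppose it is. We may assume that $V$ is simple, so it is the twist of $V_0\otimes K_1$
by a closed form $\alpha$, as in Lemma~\ref{lem:TL}(2). If $V'$ is a composition factor
of $(V_0,\nabla_2)$, then $V'\otimes K_1$ is simple for $\nabla_\xi$. Indeed, the
$z$-adic reduction of a submodule is a $\nabla_2$-submodule of $V'$ of the same
dimension. So some $V'$ is of the form $[a]$, with $s=a+\alpha(\xi)+\xi u/u$ for some
$u\in K_1^*$.

Apply Lemma~\ref{lem:form} to the closed form $\beta=\alpha+du/u$. We get $\beta_3=0$,
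so $\beta$ is a closed form over $K_0$ and $s=a+\beta_2$. Thus $[s]$ is a composition
factor, for $\nabla_2$, of a connection over $K_0$, namely the twist of $V_0$ by
$\beta$. Extend scalars to $\bar L\Pui{s}\Pui{x}$ and apply Lemma~\ref{lem:TL}(2) with
$t=x$. We find a closed form $\beta'$ with $\beta_2'=s$. Then
$1=\partial_s\beta_2'=x\partial_x\beta_1'$, which is impossible.
\end{proof}

Let $\fo$ be the $r$-adic valuation ring of $K_2$. In the next two proofs we replace
$r$ by a suitable root, so that all the data are defined over $K_1((r))$, and we work
over $K_1[[r]]$.

\begin{lemma}\label{lem:flat}
Let $V$ be a connection over $K_2$ and let $\Lambda$ be a lattice stable under
$\nabla_\xi$. If $\nu\in V$ and $(\nabla_\xi-s)\nu\in\Lambda$, then $\nu\in\Lambda$.
\end{lemma}

\begin{proof}
Decompose $V$ as in Lemma~\ref{lem:TL}(1). The iterates of $\nabla_\xi$ on any vector
are bounded, so $\alpha(\xi)=0$ on each summand. Twisting the summands therefore leaves
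$\nabla_\xi$ unchanged, and we may assume that a lattice $\Lambda_0$ is stable under
all the $\nabla_j$.

Suppose $\nu\notin\Lambda$. After multiplication by a power of $r$, it spans a copy of
$[s]$ in $r^{-1}\Lambda/\Lambda$. This is a subquotient of
$r^{-j}\Lambda_0/r^j\Lambda_0$ for $j$ large. So $[s]$ is a composition factor of
$\Lambda_0/r\Lambda_0$, contradicting Lemma~\ref{lem:factor}.
\end{proof}

\begin{proposition}\label{prop:orbit}
Let $\fh\subseteq\gl_N(K_2)$ be a Lie subalgebra and let $X_1,X_2,X_3\in\gl_N(K_2)$.
Suppose that the operators $D_j=\delta_j-X_j$ satisfy
\begin{equation}\label{eq:MC}
[D_j,\fh]\subseteq\fh,\qquad[D_i,D_j]\in\fh .
\end{equation}
Define $X_\delta$ and $D_\delta$ by linearity. If $X_\xi\in\gl_N(\fo)+\fh$, then
$X_\eta\in\gl_N(\fo)+\fh$.
\end{proposition}

\begin{proof}
Changing $X_2$ by an element of $\fh$, we may assume $X_\xi\in\gl_N(\fo)$. Let $\fn$ be
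the normalizer of $\fh$. We first prove the conclusion with $\fn$ in place of $\fh$.

Let $v$ be a primitive integral Pl\"ucker vector of $\fh$. The group
$G=\GL_N\times\mathbb G_m$ acts on the Pl\"ucker space by conjugation and scaling. Put
$\mathfrak l=\Lie(G)(K_1[[r]])$. By \eqref{eq:MC}, each $\delta v-X_\delta v$ is a
multiple of $v$. Hence $\xi v\in\mathfrak lv$. Apply Lemma~\ref{lem:orbit} to $v$
modulo $r^j$ and to $G(C[r]/r^j)$, regarded as an algebraic group over $C$. We get
$\eta v\in\mathfrak lv$ modulo $r^j$ for every $j$, so $\eta v\in\mathfrak lv$ by
Krull's intersection theorem. This means that $X_\eta=Y+\nu$ with $Y\in\gl_N(\fo)$ and
$\nu\in\fn$.

By \eqref{eq:MC}, the operators $\ad D_j$ make $\fn/\fh$ a connection. The image
$\Lambda$ of $\fn\cap\gl_N(\fo)$ is a lattice stable under $\ad D_\xi$. Since
$[\xi,\eta]=s\eta$, we have $[D_\xi,D_\eta]\equiv sD_\eta$ modulo $\fh$. Substituting
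$D_\eta=\eta-Y-\nu$ gives
\[
[D_\xi,\nu]-s\nu\equiv\eta(X_\xi)-\xi(Y)+[X_\xi,Y]+sY\pmod{\fh}.
\]
The left side lies in $\fn$ and the right side is integral, so their common class lies
in $\Lambda$. By Lemma~\ref{lem:flat}, $\nu\in\gl_N(\fo)+\fh$.
\end{proof}

\section{Cosets and orbits}\label{sec:no}

Call $a=(s,x,z,r)\in\OO^4$ \emph{steep} if its coordinates are nonzero and $s$,
$x/s^m$, $z/x^m$ and $r/z^m$ are infinitesimal for all $m$. We record three properties
of steep points. They hold likewise for triples $(s,x,z)$, with $K_1$ in place of $K_2$
and with (c) omitted.

\begin{itemize}
\item[(a)] Evaluation at $a$ identifies $\mathbb F$ with the substructure generated by
$a$. This follows from the description of elements of $\mathbb F$ as monomials times
units. By that description and quantifier elimination, multiplying the coordinates of
$a$ by elements infinitesimally close to $1$ does not change its type. So $a$ is
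interior to every $\emptyset$-definable set containing it.
\item[(b)] By (a), differentiating definable functions at $a$ defines derivations
$\delta_j$ of $F=\dcl(a)$. As $F$ is algebraic over $\mathbb F$, it embeds in $K_2$
over $\mathbb F$. Any such embedding respects the $\delta_j$. We fix one.
\item[(c)] An element $u\in F$ lies in $\fo$ if and only if $|u|\leq|z|^{-n}$ for some
$n\in\mathbb N$. Indeed, the two conditions define valuation rings of $F$ which agree
on $\mathbb F$. There they give a coarsening of a henselian valuation, and this extends
uniquely to $F$.
\end{itemize}

We also need one property of the leaves of \eqref{eq:ex}:
\begin{equation}\label{eq:sep}
(s,x,z,r)\,E\,(s,x,z',r)\ \text{ and }\ 0<|x|<1
\quad\Longrightarrow\quad|z-z'|\leq|r/x| .
\end{equation}
To see this, note that modulo $r$ the flow is that of $\tau\xi_0$ for some
$\tau\in p^4R$. That flow changes $x$ by $\tau x$ times a unit, so $|\tau x|\leq|r|$.
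It changes $z$ by a multiple of $\tau$.

\begin{proof}[Proof of Theorem~\ref{thm:no}(1)]
Suppose $a\mapsto(c(a),\sigma(a))$ is a reduction, and restrict it to the hyperplane
$r=0$. Choose a basis of $\fh=\Lie(H_c)$ as a definable function of $c$. Then $c$ and
this basis are constant on leaves, and $\sigma^{-1}\xi\sigma\in\fh$ wherever the
derivative exists.

Evaluate at a steep triple. Then $c$ and $\fh$ are defined over $C$. So $\eta c=0$, and
$\sigma^{-1}\eta\sigma\in\fh$ by Proposition~\ref{prop:coset}. By (a), these two
conditions hold on a nonempty open subset of $R^3$ on which $c$ and $\sigma$ are
analytic, $z\neq0$ and $0<|x|<1$. There $c$ and $\sigma H_c$ are locally constant as
functions of $z$. This contradicts \eqref{eq:sep}, since $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:no}(2)]
Suppose $\sigma$ is a reduction. By Ado's theorem, embed $\fg=\Lie(G)$ in some
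$\gl_N(L)$. Let $H_a$ be the stabilizer of $\sigma(a)$ and let $\fh_a$ be its Lie
algebra. For $aEb$, choose definably $g_b(a)\in G$ with $\sigma(a)=g_b(a)\sigma(b)$.

A leaf on which $r\neq0$ is open in its hyperplane $r=\text{constant}$. Let $\Omega$ be
the set of $a$ with $r\neq0$ such that $g_b$ is of class $C^2$ near $a$ for some $b$ in
the leaf of $a$. By Fact~\ref{fact}(1), the complement of $\Omega$ has empty interior.
So $\Omega(M)$ contains all steep points. For $a\in\Omega$ choose such a $b$ definably.
For a vector $\delta$ tangent to the leaf at $a$, put
\[
X_\delta(a)=(\delta g_b)(a)\,g_b(a)^{-1}\in\fg ,
\]
where $b$ is held fixed while differentiating.

Two maps $g_b$ and $g_{b'}$ differ on the right by a map into a fixed coset of $H_b$.
So $X_\delta(a)$ is independent of $b$ modulo $\fh_a$. Moreover
$\fh_a=\operatorname{Ad}(g_b(a))\fh_b$. Computing locally with a fixed $b$, the
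Maurer--Cartan equation shows that \eqref{eq:MC} holds outside a definable set with
empty interior. It therefore holds in $K_2$ at every steep point.

We use the following observation. Let $a(t)$ be a curve in $\Omega$ contained in one
leaf, and let $g(t)$ be a curve in $G$. Assume both are definable and differentiable on
a ball. Then the following are equivalent:
\begin{itemize}
\item[(i)] $g(t)^{-1}\sigma(a(t))$ takes finitely many values;
\item[(ii)] $g'(t)g(t)^{-1}\equiv X_{a'(t)}(a(t))$ modulo $\fh_{a(t)}$ for all but
finitely many $t$.
\end{itemize}
Indeed, the congruence says that $t\mapsto g(t)^{-1}g_b(a(t))H_b$ has derivative zero,
and definable functions of one variable are analytic outside a finite set. Finiteness
is uniform in definable families, so the equivalence also holds in $M$.

Start with a steep point $b$ and let $a(t)=\exp(t\xi_0)(b)$ for $t\in p^4\OO$. The flow
preserves the absolute values of the coordinates, so every $a(t)$ is steep. The curve
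$g(t)=g_b(a(t))$ satisfies (i). \emph{Since $G$ is compact}, Lemma~\ref{lem:gen} shows
that $g$ has components in $\cA$ on some ball. There $g'g^{-1}$ is bounded. By (ii) and
(c), there is a steep point $a=(s,x,z,r)$ at which $X_\xi\in\gl_N(\fo)+\fh_a$.

Proposition~\ref{prop:orbit} gives $X_\eta\in\gl_N(\fo)+\fh_a$ over $K_2$. This
descends to $F=\dcl(a)$, as one sees by extending a basis of
$\fh_a\cap\gl_N(\fo\cap F)$ to a basis of $\gl_N(\fo\cap F)$. By (c), there are
$n\in\mathbb N$ and a $\emptyset$-definable $\fg$-valued function $Y$ such that
\[
X_\eta\equiv Y\pmod{\fh},\qquad|Y|\leq|z|^{-n}
\]
at $a$, and hence at every point of the same type.

Now consider the curve $a(t)=(s,x,z(t),r)$, where $z(t)=z+z^{n+3}t$ and $t\in\OO$. By
(a), all its points have the same type as $a$. Its velocity is
$z^{n+3}z(t)^{-2}\eta$, and the function
\[
Z(t)=z^{n+3}z(t)^{-2}\,Y(a(t))
\]
is bounded. By Lemma~\ref{lem:gen}, $Z$ has components in $\cA$ on some ball. By
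Cauchy's theorem with analytic parameters, the equation $g'g^{-1}=Z$ has a definable
solution in $G(M)$ on a smaller ball. So (ii) holds. The implication from (ii) to (i)
is local on the curve, and leaves are open in the hyperplane, so it applies to any
curve in $\Omega$ on which $r$ is constant. Thus $g(t)^{-1}\sigma(a(t))$ takes finitely
many values on this ball.

In particular, there are distinct $t_1,t_2\in R$ such that $\sigma(a(t_1))$ and
$\sigma(a(t_2))$ lie in the same orbit. Then $a(t_1)\,E\,a(t_2)$, and \eqref{eq:sep}
gives $|(t_1-t_2)z^{n+3}|\leq|r/x|$. This is impossible, because $a$ is steep.
\end{proof}

\end{document}
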